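\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hq}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\bu}{\mathbf u}
\newcommand{\tu}{\widetilde{\mathbf u}}
\newcommand{\qi}{\mathbf i}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\title[Stable Yang--Mills--Higgs fields near the BPS limit]
{Classification of stable $SU(2)$ Yang--Mills--Higgs fields in $\mathbb R^3$ near the BPS limit}
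\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $SU(2)$ Yang--Mills--Higgs equations in $\R^3$ with small
positive Higgs coupling $\lambda$, without any symmetry assumption.  We first
classify the stable solutions.  Given an energy bound, and $\lambda$ below a
threshold depending on that bound, a solution with nonnegative Hessian is the
vacuum, the 't~Hooft--Polyakov monopole, or its antimonopole, up to
translations and gauge transformations.  We then prove that, for all small
$\lambda$, the 't~Hooft--Polyakov monopole is the unique energy minimizer
among all configurations of charge one.  Both proofs start from the BPS
factorization of the Hessian.  Summed over the quaternionic multiples of a
zero mode, the Hessian is bounded by an exchange integral minus a direct
integral, and this makes a concentrated multi-monopole unstable.  The
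remaining configurations are excluded by a version of Earnshaw's theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Background and motivation}
The $SU(2)$ Yang--Mills--Higgs model is the simplest gauge theory with smooth
magnetic monopoles of finite energy.  Its spherically symmetric solution of
unit charge was found by 't~Hooft \cite{tH} and Polyakov \cite{Po}.  When the
Higgs coupling $\lambda$ vanishes, the Bogomolny--Prasad--Sommerfield (BPS)
factorization \cite{Bo,PS} reduces energy minimization to a first-order
equation.  The minimizers of charge $k$ then form a moduli space of dimension
$4k$ \cite{AH}, and Taubes \cite{Ta83} proved that all other solutions are
unstable.  For $\lambda>0$ the Higgs field is massive, and its attraction no
longer cancels the magnetic repulsion at long range \cite{Ma}.  One expects,
in parallel with the conjectures of Jaffe and Taubes \cite{JT} for type~II
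vortices, that only the vacuum and the symmetric solutions of charge $\pm1$
are stable, and that the latter minimize the energy in their sectors.

This paper proves the minimality statement for small $\lambda>0$, and the
stability statement for small $\lambda>0$ at bounded energy.  Earlier results
for $\lambda>0$ concern particular solutions.  The Hessian at the symmetric
monopole was studied numerically by Baacke \cite{Ba} and analytically by
Androulakis--Dostoglou \cite{AD}; see also the gluing construction of Badran
\cite{Bad}.  We claim no novelty for the local stability of that solution at
small $\lambda$.  Numerical work on axially symmetric multi-monopoles
\cite{KKT} supports repulsion.  Non-minimal solutions exist for every
$\lambda>0$ \cite{ST}, so a stability hypothesis is needed.  For vortices,
the stability of the symmetric solutions was determined by Gustafson--Sigal
\cite{GS}, and minimizers at large coupling were treated by Rivi\`ere
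\cite{Ri}.  We know of no earlier classification of stable monopoles, and no
earlier proof that the 't~Hooft--Polyakov solution is a global minimizer, at
any finite positive coupling.

Our strategy comes from the near-BPS analysis of Jin--Seok--Yuan \cite{JSY}
for the Chern--Simons gauged Landau--Lifshitz equation.  They factorize the
Hessian at the self-dual point, read its kernel from a first-order system,
and control zero modes while the spectral gap closes.  In charge one this
scheme leads to uniqueness.  In higher charge we run it in the opposite
direction: zero modes of the limit are continued to $\lambda>0$ without loss
of $L^2$ mass and become negative directions.  The averaging of second
variations is due to Bourguignon--Lawson \cite{BL} and Taubes \cite{Ta83}.
Our decay estimates follow \cite{JT}, and the function space and compactness
argument of Section~\ref{sec:one} are modelled on \cite{Ta83,Ta85}.  The new
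ingredient is Proposition~\ref{prop:exchange}, which controls the contribution
of the Higgs potential to the average.  It rests on the comparison of direct
and exchange integrals familiar from Hartree--Fock theory.

\subsection{The Yang--Mills--Higgs system}
Identify $\mathfrak{su}(2)$ with $(\R^3,\times)$.  A \emph{configuration} is a
pair $\bu=(A,\Phi)$ of $\R^3$-valued fields $A_1,A_2,A_3,\Phi\in
H^1_\loc(\R^3)$.  Set
\begin{gather*}
 D_i=\partial_i+A_i\times,\qquad
 F_{ij}=\partial_iA_j-\partial_jA_i+A_i\times A_j,\\
 B_k=\tfrac12\epsilon_{ijk}F_{ij},\qquad E_k=D_k\Phi,\qquad
 \rho=|\Phi|,\qquad U=\tfrac\lambda2(1-\rho^2),\qquad m=\sqrt\lambda .
\end{gather*}
Repeated indices are summed.  The energy is
\[
 \cE_\lambda(\bu)=\frac12\int_{\R^3}
 \Bigl(|B|^2+|E|^2+\frac\lambda4(1-\rho^2)^2\Bigr)dx .
\]
A \emph{solution} is a smooth configuration of finite energy satisfying
\begin{equation}\label{eq:EL}
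 \curl_AB=-\Phi\times E,\qquad D_iE_i=-U\Phi .
\end{equation}
Every configuration satisfies the Bianchi identities
\begin{equation}\label{eq:Bianchi}
 D_iB_i=0,\qquad \curl_AE=B\times\Phi .
\end{equation}
Two configurations are \emph{equivalent} if they differ by a translation and
a gauge transformation in $H^2_\loc(\R^3;SO(3))$.  The \emph{vacuum} is $A=0$
with $\Phi$ a constant unit vector.

\subsection{Charge, stability, and the symmetric monopole}
The magnetic charge is $N(\bu)=\frac1{4\pi}\int\langle B,E\rangle$.  It is
unchanged by compactly supported variations, and
\begin{equation}\label{eq:Bog}
 \cE_\lambda(\bu)=4\pi N(\bu)+\frac12\|B-E\|_2^2
   +\frac\lambda8\|1-\rho^2\|_2^2 .
\end{equation}
The map $\Phi\mapsto-\Phi$ preserves the energy and reverses the charge.  A
solution is \emph{stable} if
\[
 Q(v):=\frac{d^2}{dt^2}\Big|_{t=0}\cE_\lambda(\bu+tv)\ge0
 \qquad\text{for all }v=(a,\phi)\in C_c^\infty(\R^3).
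\]

With $r=|x|$ and $\hat x=x/r$, the symmetric configurations are
\[
 A_i=\frac{K(r)-1}{r}\,\hat x\times e_i,\qquad \Phi=-h(r)\hat x ,
\]
where $(h,K)$ runs from $(0,1)$ at $r=0$ to $(1,0)$ at infinity.  They have
$N=1$.  For every $\lambda>0$ the energy has a minimizer in this class, and it
is a smooth solution \cite{TFS,Ra}.  We fix such a minimizer
$\tu_\lambda=(\widetilde A_\lambda,\widetilde\Phi_\lambda)$ and call it the
\emph{'t~Hooft--Polyakov monopole}.  For $\lambda=0$ we take the
Prasad--Sommerfield solution $\tu_0$ of $B=E$, whose profiles are
\[
 h_0=\coth r-\frac1r,\qquad K_0=\frac r{\sinh r}.
\]
Testing with $K_0$ and $\min\{1,h_0/h_0(R)\}$ for large $R$ gives
\begin{equation}\label{eq:limit-energy}
 \cE_\lambda(\tu_\lambda)\longrightarrow4\pi\qquad(\lambda\downarrow0).
\end{equation}

\subsection{Main results}
The first theorem covers all charges, including zero, and assumes no
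minimality.

\begin{thm}[Classification of stable solutions]\label{thm:stable}
For every $M>0$ there is $\lambda_M>0$ with the following property.  If
$0<\lambda<\lambda_M$, then a solution with $\cE_\lambda\le M$ is stable if and
only if it is equivalent to the vacuum, to
$(\widetilde A_\lambda,\widetilde\Phi_\lambda)$, or to
$(\widetilde A_\lambda,-\widetilde\Phi_\lambda)$.
\end{thm}

Thus the stable BPS monopoles of charge $|k|\ge2$ have no stable continuation
to $\lambda>0$.  The second theorem compares $\tu_\lambda$ with all
configurations of its charge.

\begin{thm}[Global minimality in charge one]\label{thm:min}
There is $\lambda_*>0$ such that, for $0<\lambda<\lambda_*$, every
configuration $\bu$ of finite energy with $N(\bu)=1$ satisfies
\[
 \cE_\lambda(\bu)\ge\cE_\lambda(\tu_\lambda).
\]
Equality holds only if $\bu$ is equivalent to $\tu_\lambda$.
\end{thm}

We do not prove these statements for all $\lambda$.  Both thresholds come from
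compactness, and $\lambda_M$ depends on $M$; see Remark~\ref{rem:limits}.

\subsection{Organization of the paper}
Section~\ref{sec:factor} factorizes the Hessian and collects a priori bounds.
Section~\ref{sec:clusters} decomposes a sequence of stable solutions into BPS
clusters, and shows that the clusters have the same sign and lie within
distance $o(1/m)$ of one another.  Section~\ref{sec:multi} shows that their
total charge is $\pm1$.  Section~\ref{sec:one} establishes uniqueness in
charge one and concludes the proofs of both theorems.

\section{Quaternionic factorization and a priori bounds}\label{sec:factor}

\subsection{The factorized Hessian}
Put $D_4=\Phi\times$ and $F_{i4}=-F_{4i}=E_i$, and write a variation as
$v=(v_1,\dots,v_4)=(a,\phi)$.  Greek indices run from $1$ to $4$, and
$|F|^2=|B|^2+|E|^2$.  Define
\[
 \|v\|_{\bu}^2=\sum_\mu\|D_\mu v\|_2^2 .
\]
The Kato and Sobolev inequalities give $\|v\|_6\le C\|v\|_\bu$ for $v\in L^6$.

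Let $\qi_1,\qi_2,\qi_3$ be the imaginary units of the quaternions $\Hq$.  We
identify $v$ with $a_k\qi_k-\phi\in\Hq\otimes\R^3$, and $B,E$ with
$B_k\qi_k,E_k\qi_k$.  On $\Hq\otimes\R^3$ the symbols $\times$ and $\cdot$ act
on the factor $\R^3$, while the factors in $\Hq$ are multiplied.  For example
$E\cdot v\in\Hq$ and $|E\cdot v|\le|E||v|$.  Brackets
$\langle\,,\rangle$ denote the Euclidean inner product.  Set
\[
 \mathsf D=\qi_kD_k,\qquad \cD=\mathsf D+\Phi\times,\qquad
 \cD^*=\mathsf D-\Phi\times .
\]
Since $\mathsf D^2=-D_iD_i+B\times$ and $[\mathsf D,\Phi\times]=E\times$,
\begin{equation}\label{eq:Weitz}
 \cD^*\cD=-D_\mu D_\mu+(B+E)\times,\qquad
 \cD\cD^*=-D_\mu D_\mu+(B-E)\times .
\end{equation}

\begin{lemma}[Factorization and averaging]\label{lem:average}
For $v\in C_c^\infty$,
\begin{equation}\label{eq:Q}
 Q(v)=\|\Ima\cD v\|_2^2-\int\langle B-E,\bar v\times v\rangle
      +\int\bigl(\lambda(\Phi\cdot\phi)^2-U|\phi|^2\bigr).
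\end{equation}
Consequently, with $q$ running over $1,\qi_1,\qi_2,\qi_3$,
\begin{equation}\label{eq:average}
 \sum_qQ(vq)=3\|\cD v\|_2^2+\int\bigl(\lambda|\Phi\cdot v|^2-U|v|^2\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Direct multiplication gives
\begin{align*}
 \cD v&=-(D_ia_i+\Phi\times\phi)
   +(\curl_Aa-D\phi+\Phi\times a)_k\,\qi_k,\\
 \bar v\times v&=(2a_k\times\phi-\epsilon_{kij}a_i\times a_j)\,\qi_k .
\end{align*}
Hence, along $\bu+tv$, the field $B-E$ changes by
$t\Ima\cD v-\frac{t^2}2\bar v\times v$.  Now \eqref{eq:Q} follows from
\eqref{eq:Bog}.  Right multiplication by $q$ commutes with $\cD$ and replaces
$\bar v\times v$ by $\bar q(\bar v\times v)q$.  For $p\in\Hq$ we have
\[
 \sum_q\bar qpq=4\Rea p,\qquad \sum_q|\Rea(pq)|^2=|p|^2,\qquad
 \sum_q|\Ima(pq)|^2=3|p|^2 .
\]
Since $\bar v\times v$ is imaginary, this proves \eqref{eq:average}.
\end{proof}

\begin{lemma}[Product estimate]\label{lem:product}
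If $\rho\le1$ and $v,w\in L^6$, then
\[
 \|v_\mu\times w_\nu\|_2\le C(1+\|1-\rho\|_6)\,\|v\|_\bu\|w\|_\bu .
\]
\end{lemma}
\begin{proof}
Splitting vectors into parts parallel and perpendicular to $\Phi$ gives
\[
 |v_\mu\times w_\nu|\le|\Phi\times v||w|+|v||\Phi\times w|+(1-\rho)|v||w| .
\]
Apply H\"older's inequality and
$\|\Phi\times v\|_3^2\le\|\Phi\times v\|_2\|v\|_6$.
\end{proof}

\subsection{Estimates for solutions}
Equations \eqref{eq:EL} and \eqref{eq:Bianchi} imply
\begin{gather}
 \Delta\rho^2=2|E|^2-2U\rho^2,\label{eq:rho}\\
 D_\mu D_\mu B=F*F,\qquad
 D_\mu D_\mu E=F*F-UE+\lambda(\Phi\cdot E)\Phi ,\label{eq:Bochner}
\end{gather}
where $F*F$ denotes sums of cross products of components of $F$.

\begin{lemma}[A priori bounds]\label{lem:apriori}
Let $0<\lambda\le1$, and let $\bu$ be a solution with $\cE_\lambda(\bu)\le M$.
Then $\rho\le1$ and
\[
 \|1-\rho\|_6+\|U\|_1+\|DF\|_2\le C(M).
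\]
On every ball of a fixed radius $r_0(M)$ there is a gauge in which
$\|\bu\|_{C^k}\le C(k,M)$ for all $k$.  Any sequence of such solutions has a
subsequence that converges smoothly on compact sets, modulo gauge.
\end{lemma}
\begin{proof}
By \eqref{eq:rho}, $(\rho^2-1)_+$ is subharmonic.  It lies in $L^2$, so it
vanishes.  Sobolev's inequality gives $\|1-\rho\|_6\le C\|E\|_2$.  Testing
\eqref{eq:rho} with cutoffs $\chi(x/R)$ and letting $R\to\infty$ gives
$\int U\rho^2=\|E\|_2^2$.  Also $\int U(1-\rho^2)\le4M$, so $\|U\|_1\le C(M)$.

On balls of radius $r_0(M)$ the $L^{3/2}$ norm of the curvature is small.
Uhlenbeck's theorem \cite{Uh} therefore provides a Coulomb gauge with $A$
bounded in $H^1$.  In this gauge \eqref{eq:EL} is a subcritical elliptic
system, and bootstrapping gives the $C^k$ bounds; see \cite[Chapter~V]{JT}.
Compactness follows by patching gauges.  Finally, \eqref{eq:Bochner} is a
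linear system for $F$ with bounded coefficients, which bounds $\|DF\|_2$.
\end{proof}

For these solutions and their limits the coefficients of $Q$ are bounded.
Hence Lemma~\ref{lem:average} and the stability inequality extend to all
$v\in L^2$ with $Dv\in L^2$.

\subsection{Stable solutions at the BPS point}
We use the following published results.

\begin{prop}[BPS monopoles]\label{prop:BPS}
Let $\bu$ be a configuration with $\cE_0(\bu)<\infty$, $B=E$ and
$1-\rho\in L^6$.
\begin{enumerate}
\item It is smooth in a suitable gauge, and $k=N(\bu)$ is a nonnegative integer
 \cite{JT}.  Thus $\|B\|_2^2=\|E\|_2^2=4\pi k$.
\item The space of $L^2$ solutions of $\cD w=0$ has real dimension $4k$
 \cite{We,Ta83,AH}.
\item If $k=1$, then $\bu$ is equivalent to $\tu_0$ \cite{Hi,Do,AH}.
\end{enumerate}
\end{prop}

The next lemma is due to Taubes \cite{Ta83}, following \cite{BL}.  We include
the short proof.

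\begin{lemma}[Stability implies self-duality]\label{lem:Taubes}
Let $\bu$ be a stable solution for $\lambda=0$, with $\Phi$ and $F$ bounded and
$DF\in L^2$.  Then $B=E$ or $B=-E$.
\end{lemma}
\begin{proof}
Put $v=B+E$ and $S=B-E$.  By \eqref{eq:EL} and \eqref{eq:Bianchi}, $\cD v=0$.
Stability and \eqref{eq:average} show that every $vq$ lies in the null space of
$Q$.  Polarizing \eqref{eq:Q} then gives
\[
 \sum_{j,k}(v_j\times S_k)\,\qi_j\,q\,\qi_k=0\qquad\text{for all }q\in\Hq .
\]
The nine maps $q\mapsto\qi_jq\qi_k$ are linearly independent, so
$v_j\times S_k=0$ for all $j,k$.

Suppose that neither $v$ nor $S$ vanishes identically.  Solutions are real
analytic in local Coulomb gauges, so both fields are nonzero on a dense set.
There all components of $F$ are parallel.  Hence $F*F=0$ everywhere, and
$|F|^2$ is subharmonic by \eqref{eq:Bochner}.  Being integrable, it vanishes,
which is a contradiction.
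\end{proof}

\section{Cluster decomposition and the forces between clusters}
\label{sec:clusters}

In this section $\lambda_n\downarrow0$, and $\bu_n$ are stable solutions with
$\cE_{\lambda_n}(\bu_n)\le M$.  We pass to subsequences freely and often omit
the index $n$.  Constants do not depend on $n$.  Where $\Phi\ne0$ we write
$\omega=\Phi/\rho$.

\subsection{Clusters and exterior decay}

\begin{prop}[Cluster decomposition]\label{prop:clusters}
There are points $x_n^1,\dots,x_n^p$, $p\ge0$, with diverging mutual distances,
and nonzero integers $k_1,\dots,k_p$, with the following properties.
\begin{enumerate}
\item Modulo gauge, $\bu_n(\cdot+x_n^i)$ converges smoothly on compact sets to
a solution $\bu^i$ of $B=\sgn(k_i)E$ with $N(\bu^i)=k_i$ and $1-\rho\in L^6$.
\item Let $d=\min_i|x-x_n^i|$.  Where $\rho\ge\frac12$,
\begin{equation}\label{eq:charged}
 |D^{k+1}\omega|+|D^k(\omega\times F)|\le C_ke^{-d/4}\qquad(k\ge0),
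\end{equation}
and everywhere
\begin{equation}\label{eq:neutral}
 |F|\le C(1+d)^{-2},\qquad 1-\rho\le C(1+d)^{-1}e^{-md/2}.
\end{equation}
\item $\cE_{\lambda_n}(\bu_n)\to4\pi\sum|k_i|$ and $N(\bu_n)\to\sum k_i$.
\end{enumerate}
If $p=0$, then $\bu_n$ is equivalent to the vacuum.
\end{prop}
\begin{proof}
\emph{Step 1: the clusters.}
Fix a small $\varepsilon\in(0,\frac12)$, to be chosen in Step~2, and put
\[
 Z_n=\{1-\rho+|F|+|DF|\ge\varepsilon\}.
\]
By Lemma~\ref{lem:apriori}, the three functions involved are uniformly
Lipschitz and are bounded in $L^6$, $L^2$ and $L^2$ respectively.  So $Z_n$ is
covered by a bounded number of unit balls.  We can therefore choose
$x_n^i\in Z_n$, with diverging mutual distances, such that
$Z_n\subset\{d\le R_0\}$ for a fixed $R_0$.

The limits $\bu^i$ given by Lemma~\ref{lem:apriori} are stable solutions for
$\lambda=0$ with $1-\rho\in L^6$.  They have $F\not\equiv0$, because
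$x_n^i\in Z_n$.  Lemma~\ref{lem:Taubes} and Proposition~\ref{prop:BPS} give (1).

\step{Step 2: the charged components.}
Let $\Psi=\Phi\times F$.  By \eqref{eq:EL} and \eqref{eq:Bochner},
\[
 |D_iD_i\Psi-\rho^2\Psi|\le 2U|\Psi|+2|E_i\times D_iF|+|F*F| .
\]
Outside $Z_n$ we have $U\le\varepsilon$ and $|F*F|\le C\varepsilon|\Psi|$.
Moreover $|\Phi\times DF|\le|D\Psi|+C\varepsilon|\Psi|$, and hence
$|E_i\times D_iF|\le C\varepsilon(|\Psi|+|D\Psi|)$.  For small $\varepsilon$ it
follows that $\Delta|\Psi|^2\ge|\Psi|^2$ outside $Z_n$.

Since $\Psi\to0$ at infinity, comparison with $\sum_ie^{-|x-x_n^i|}$ gives
$|\Psi|\le Ce^{-d/2}$.  Interpolation with the local $C^k$ bounds gives
$|D^k\Psi|\le C_ke^{-d/4}$.  As $\rho D\omega$ is the part of $E$
perpendicular to $\omega$, this proves \eqref{eq:charged}.

\step{Step 3: the neutral components.}
Choose smooth functions $\zeta,\Theta$ on $[0,1]$, constant near $0$, with
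$\zeta(t)=1/t$ and $\Theta(t)=1-t$ for $t\ge\frac12$, and with
$\Theta\ge\frac12$ on $[0,\frac12]$.  Define a vector field and a function by
\[
 \beta_k=\zeta(\rho)\,\Phi\cdot B_k,\qquad \sigma=\Theta(\rho).
\]
Both belong to $L^2$.  Where $\rho\ge\frac12$, equations \eqref{eq:EL} and
\eqref{eq:Bianchi} give
\begin{equation}\label{eq:abelian}
\begin{gathered}
 \dv\beta=D_i\omega\cdot B_i,\qquad
 (\curl\beta)_k=\epsilon_{kij}D_i\omega\cdot B_j,\\
 -\Delta\sigma+\tfrac\lambda2\rho(1+\rho)\sigma=\rho|D\omega|^2 .
\end{gathered}
\end{equation}
Put $c(\rho)=\max\{\frac12\rho(1+\rho),\frac38\}$ and
$g=-\Delta\sigma+\lambda c(\rho)\sigma$.  Then, on all of $\R^3$,
\begin{equation}\label{eq:sources}
 |\dv\beta|+|\curl\beta|+|g|\le Ce^{-d/4}.
\end{equation}
Let $G_s(x)=e^{-s|x|}/(4\pi|x|)$.  We have
\begin{equation}\label{eq:BiotSavart}
 \beta=-\nabla G_0*\dv\beta+\curl(G_0*\curl\beta),
\end{equation}
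so $|\beta|\le C(1+d)^{-2}$.  The maximum principle gives
$\sigma\le G_{m/2}*|g|$, and therefore $\sigma\le C(1+d)^{-1}e^{-md/2}$ for
small $m$.  It follows that $|\Delta\sigma|\le C(1+d)^{-3}$, and the interior
gradient estimate gives $|\nabla\sigma|\le C(1+d)^{-2}$.  With
\eqref{eq:charged}, this proves \eqref{eq:neutral}.

By \eqref{eq:neutral}, $\int_{d>R}|F|^2\le C/R$ and
$\lambda\|1-\rho^2\|_2^2\le Cm$.  Hence (3) follows from (1).  If $p=0$, the
same arguments give $\Psi=0$, $\beta=0$ and $\sigma=0$.  Then $F=0$ and
$\rho=1$.
\end{proof}

\subsection{The limiting point-charge Hessian}
Put $\Gamma_\tau(x)=e^{-\tau|x|}/|x|$ for $0\le\tau<\infty$, and
$\Gamma_\infty=0$.

\begin{lemma}[Stability of the blow-down]\label{lem:blowdown}
Let $\ell_n\to\infty$ and $m_n\ell_n\to\tau\in[0,\infty]$.  Suppose that each
sequence $x_n^i/\ell_n$ converges or tends to infinity, and let $b_1,\dots,b_s$
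be the distinct finite limits.  Suppose that the clusters with limit $b_j$ all
have the same sign, and let $\kappa_j\neq0$ be their total charge.  Then
\[
 V(b_1,\dots,b_s)=4\pi\sum_{j<l}
 \bigl(\kappa_j\kappa_l\Gamma_0-|\kappa_j\kappa_l|\Gamma_\tau\bigr)(b_j-b_l)
\]
has nonnegative Hessian at $(b_1,\dots,b_s)$.
\end{lemma}
\begin{proof}
\emph{Step 1: the limiting fields.}
Integrate $\dv\beta$, $\curl\beta$ and $g$ over the set of points whose nearest
center is $x_n^i$.  By \eqref{eq:sources} and dominated convergence, the three
integrals converge to those of $\bu^i$.  These equal $4\pi k_i$, $0$ and
$4\pi|k_i|$, for the following reasons.  The flux of $\beta$ at infinity is
that of $\Phi\cdot B$, namely $\int\langle B,E\rangle$.  The field
$\curl\beta$ is divergence free and decays exponentially.  Finally
$-\nabla\sigma=\sgn(k_i)\beta$ outside a ball.

We also have $\sigma=G_m*(g+\lambda(1-c)\sigma)$, where
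\[
 \|\lambda(1-c)\sigma\|_1\le C\lambda\|\sigma\|_2^2\le Cm .
\]
This and \eqref{eq:BiotSavart} show that
\begin{align*}
 \ell_n^2\beta_n(\ell_n\,\cdot)&\to\beta_*=\sum_j\beta^j,&
 \beta^j&=-\kappa_j\nabla\Gamma_0(\cdot-b_j),\\
 \ell_n\sigma_n(\ell_n\,\cdot)&\to\sigma_*=\sum_j\sigma^j,&
 \sigma^j&=|\kappa_j|\,\Gamma_\tau(\cdot-b_j),
\end{align*}
in distributions on $\Omega_*=\R^3\setminus\{b_1,\dots,b_s\}$.  By
\eqref{eq:charged}, \eqref{eq:neutral} and \eqref{eq:abelian}, elliptic
estimates improve this to $C^\infty_\loc(\Omega_*)$.  If $\tau=\infty$, the
exponential factor in \eqref{eq:neutral} shows that the second limit remains
zero after multiplication by $(m_n\ell_n)^2$.

\step{Step 2: test variations.}
Write $Q(v)=\int\langle\mathcal Lv,v\rangle$, where $\mathcal L$ is the
linearization of \eqref{eq:EL}.  For a vector field $X$ put
\[
 (T_X)_\nu=X^iF_{i\nu},\qquad\text{that is,}\qquad
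 T_X=(B\wedge X,\;X^iE_i),
\]
where $\wedge$ is the spatial cross product.  For constant $X$ this is an
infinitesimal translation combined with an infinitesimal gauge transformation,
so $\mathcal LT_X=0$.

Fix $y_1,\dots,y_s\in\R^3$.  Let $(\mathsf a,\varphi)$ be a smooth vector field
and a smooth function on $\Omega_*$, with bounded support, such that
\begin{equation}\label{eq:match}
 (\mathsf a,\varphi)=(\beta_*\wedge y_j,\,-y_j\cdot\nabla\sigma_*)
 \qquad\text{near }b_j .
\end{equation}
If $\tau=\infty$, we take $\varphi=0$.  Choose $X\in C_c^\infty(\R^3)$ equal to
$y_j$ near $b_j$, and write
\[
 (\mathsf a,\varphi)=(\beta_*\wedge X,-X\cdot\nabla\sigma_*)+(\alpha,\eta),
 \qquad \alpha,\eta\in C_c^\infty(\Omega_*).
\]
We test $\bu_n$ with
\[
 v_n=T_{X(\cdot/\ell_n)}
   +\ell_n^{-2}\bigl(\alpha(\cdot/\ell_n)\,\omega,\;\eta(\cdot/\ell_n)\,\omega\bigr).
\]
Since $X$ is constant near each $b_j$, the field $\mathcal Lv_n$ is supported
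in $\ell_n\mathcal K$ for a fixed compact set $\mathcal K\subset\Omega_*$.

On that set, \eqref{eq:charged} shows that $v_n$ is parallel to $\omega$ up to
$O(e^{-c\ell_n})$, and likewise for its derivatives.  On parallel variations
$\mathcal L$ acts as $(\curl\curl,\,-\Delta+\lambda\rho^2-U)$, apart from terms
containing $D\omega$, $D^2\omega$ or $\omega\times F$.  Step~1 therefore gives
\begin{equation}\label{eq:limit-form}
 0\le\lim_{n\to\infty}\ell_n^3Q(v_n)
 =\int_{\Omega_*}\mathsf a\cdot\curl\curl\mathsf a
   +\int_{\Omega_*}\varphi\,(-\Delta+\tau^2)\varphi .
\end{equation}
The last integral is absent if $\tau=\infty$.

\step{Step 3: evaluation.}
Define
\begin{align*}
 \mathsf a^*&=\sum_j\beta^j\wedge y_j,&
 \mathsf r_j&=\sum_{l\ne j}\beta^l\wedge(y_j-y_l),\\
 \varphi^*&=-\sum_jy_j\cdot\nabla\sigma^j,&
 \psi_j&=-\sum_{l\ne j}(y_j-y_l)\cdot\nabla\sigma^l .
\end{align*}
Let $\chi$ be a cutoff equal to one near the origin, and put
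$\chi_j=\chi((\cdot-b_j)/\delta)$.  For small $\delta$ the pair
\[
 \mathsf a=\chi(\delta\,\cdot)\,\mathsf a^*+\sum_j\chi_j\mathsf r_j,\qquad
 \varphi=\chi(\delta\,\cdot)\,\varphi^*+\sum_j\chi_j\psi_j
\]
satisfies \eqref{eq:match}.  Near $b_j$ the fields $\mathsf r_j,\psi_j$ are
smooth and solve the homogeneous equations, while in distributions
\begin{align*}
 \curl\curl\mathsf a^*&=-4\pi\sum_j\kappa_j\curl(y_j\delta_{b_j}),\\
 (-\Delta+\tau^2)\varphi^*&=-4\pi\sum_j|\kappa_j|\,y_j\cdot\nabla\delta_{b_j}.
\end{align*}
The outer cutoff and the terms quadratic in $\chi_j$ contribute $O(\delta)$ to
\eqref{eq:limit-form}.  The remaining terms contribute
\begin{align*}
 &4\pi\sum_j\bigl(-\kappa_j\,y_j\cdot\curl\mathsf r_j(b_j)
      +|\kappa_j|\,y_j\cdot\nabla\psi_j(b_j)\bigr)\\
 &\qquad=4\pi\sum_{j\ne l}
  \nabla^2\bigl(\kappa_j\kappa_l\Gamma_0-|\kappa_j\kappa_l|\Gamma_\tau\bigr)
  (b_j-b_l)\,[y_j,\,y_j-y_l].
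\end{align*}
This is $\nabla^2V[y,y]$.  Letting $\delta\to0$ proves the lemma.
\end{proof}

\begin{prop}[No forces between the clusters]\label{prop:Earnshaw}
The integers $k_1,\dots,k_p$ have the same sign, and
$m_n|x_n^i-x_n^j|\to0$ for all $i,j$.
\end{prop}
\begin{proof}
We may assume that every sequence $m_n|x_n^i-x_n^j|$ has a limit in
$[0,\infty]$.  Call a pair $(i,j)$ \emph{active} if this limit is nonzero or if
$k_ik_j<0$.  Suppose that an active pair exists.  Choose one of least distance
$\ell_n$, and translate one of its points to the origin.  Clusters at distance
$o(\ell_n)$ from each other do not form an active pair, so they have the same
sign.  Thus Lemma~\ref{lem:blowdown} applies with $s\ge2$, and $\nabla^2V\ge0$.

If $0<\tau<\infty$, then
\[
 \operatorname{tr}\nabla^2V
 =-8\pi\tau^2\sum_{j<l}|\kappa_j\kappa_l|\,\Gamma_\tau(b_j-b_l)<0,
\]
which is impossible.  If $\tau=0$ or $\tau=\infty$, the trace vanishes, and so
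$\nabla^2V=0$.  But consider the off-diagonal block belonging to the chosen
pair.  It equals $-4\pi\kappa_j\kappa_l\nabla^2\Gamma_0(b_j-b_l)$ if
$\tau=\infty$.  If $\tau=0$, the pair has opposite signs and the block is twice
this matrix.  In both cases it is nonzero.
\end{proof}

\section{Instability of multi-monopoles}\label{sec:multi}

For clusters of the same sign at distance $o(1/m)$, the Coulomb and Higgs
forces cancel to leading order.  The instability is then of order $\lambda$,
and we detect it with exact zero modes of $\cD$.

\subsection{A direct--exchange inequality}

\begin{prop}[Zero modes of a stable solution]\label{prop:exchange}
Let $0<\lambda\le1$, let $\bu$ be a stable solution, and let $v\in L^2$ satisfy
$\cD v=0$.  If $\Omega\subset\R^3$ is a ball of diameter $L$, then
\begin{equation}\label{eq:exchange}
 \int_\Omega|E|^2\int_\Omega|v|^2-\Bigl|\int_\Omega E\cdot v\Bigr|^2
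 \le mL\,e^{mL}\,\|E\|_2^2\,\|v\|_2^2 .
\end{equation}
\end{prop}
\begin{proof}
Using \eqref{eq:Weitz} with cutoffs, we see that $Dv\in L^2$.  Stability and
\eqref{eq:average} then give
\begin{equation}\label{eq:stab-average}
 \int U|v|^2\le\lambda\int|\Phi\cdot v|^2 .
\end{equation}
We write both sides as double integrals.

Put $J=E\cdot v\in L^1\cap L^2$.  Since
$\Phi\cdot\mathsf Dv=-\Phi\cdot(\Phi\times v)=0$,
\begin{equation}\label{eq:Dirac-f}
 \qi_k\partial_k(\Phi\cdot v)=J .
\end{equation}
The operator $\qi_k\partial_k$ is symmetric and its square is $-\Delta$.  Hence
\[
 \int|\Phi\cdot v|^2=\iint G_0(x-y)\langle J(x),J(y)\rangle\,dx\,dy .
\]
On the other hand, \eqref{eq:rho} reads
\[
 (-\Delta+\lambda)(1-\rho^2)=2|E|^2+\lambda(1-\rho^2)^2 .
\]
Thus $U\ge\lambda\,G_m*|E|^2$.

Define
\[
 P(x,y)=\tfrac12\bigl(|E(x)|^2|v(y)|^2+|E(y)|^2|v(x)|^2\bigr)
        -\langle J(x),J(y)\rangle .
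\]
Because $|J|\le|E||v|$, we have $P\ge0$ pointwise.  Inequality
\eqref{eq:stab-average} now implies
\[
 \iint G_m(x-y)P(x,y)\le\iint(G_0-G_m)(x-y)\langle J(x),J(y)\rangle
 \le\frac m{4\pi}\|E\|_2^2\|v\|_2^2 ,
\]
where we used $0\le G_0-G_m\le m/(4\pi)$.  Restrict the left side to
$\Omega\times\Omega$, on which $G_m(x-y)\ge e^{-mL}/(4\pi L)$.  The integral of
$P$ over $\Omega\times\Omega$ is the left side of \eqref{eq:exchange}.
\end{proof}

\subsection{Continuation of zero modes}
We return to the sequence of Section~\ref{sec:clusters} and assume $p\ge1$.  By
Proposition~\ref{prop:Earnshaw}, after replacing $\Phi_n$ by $-\Phi_n$ if
necessary, all $k_i$ are positive.  Translate $x_n^1$ to the origin, and use
gauges in which $\bu_n\to\bu^1$ smoothly on compact sets.  Write $\cD_n$ and
$\cD^1$ for the corresponding operators.

Since the photon is massless, there is no spectral gap available to continue
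the zero modes of $\cD^1$.  The Sobolev inequality takes its place.

\begin{lemma}[Zero modes persist without escaping]\label{lem:persist}
If $w\in L^2$ and $\cD^1w=0$, then there are $v_n\in L^2$ with $\cD_nv_n=0$ and
$v_n\to w$ in $L^2(\R^3)$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:clusters}(3) and \eqref{eq:Bog}, $\|B_n-E_n\|_2\to0$.
The second identity in \eqref{eq:Weitz} and Lemma~\ref{lem:product} therefore
give, for large $n$ and all $\xi\in C_c^\infty$,
\begin{equation}\label{eq:adjoint}
 \|\cD_n^*\xi\|_2^2\ge\tfrac12\|\xi\|_{\bu_n}^2\ge c\|\xi\|_6^2 .
\end{equation}
Let $\Pi_n$ be the orthogonal projection in $L^2$ onto
$\ker\cD_n=(\cD_n^*C_c^\infty)^\perp$.  Put $w_R=\chi(\cdot/R)w$, where
$\chi=1$ on the unit ball.  By \eqref{eq:adjoint},
\[
 \|w_R-\Pi_nw_R\|_2
 =\sup_\xi\frac{\int\langle\cD_nw_R,\xi\rangle}{\|\cD_n^*\xi\|_2}
 \le C\|\cD_nw_R\|_{6/5}.
\]
For fixed $R$, as $n\to\infty$,
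\[
 \|\cD_nw_R\|_{6/5}\to\|\cD^1w_R\|_{6/5}
 \le\|\nabla\chi\|_3\,\|w\|_{L^2(|x|>R)} .
\]
Letting $R\to\infty$ shows that $v_n=\Pi_nw$ converges to $w$.
\end{proof}

\begin{prop}[Only one monopole]\label{prop:single}
We have $p=1$ and $k_1=1$.
\end{prop}
\begin{proof}
Let $\Omega_n$ be the ball about the origin of radius
$\max_i|x_n^i|+m_n^{-1/2}$.  By Proposition~\ref{prop:Earnshaw}, its diameter
is $o(1/m_n)$.  By Proposition~\ref{prop:clusters},
$\int_{\Omega_n}|E_n|^2\to4\pi\sum k_i$.

Let $w\in L^2$ solve $\cD^1w=0$, and apply \eqref{eq:exchange} to the zero
modes $v_n$ of Lemma~\ref{lem:persist}.  Since $v_n\to w$ strongly and
$E_n\rightharpoonup E^1$ weakly in $L^2$, we obtain
\[
 4\pi\Bigl(\sum_ik_i\Bigr)\|w\|_2^2\le\Bigl|\int E^1\cdot w\Bigr|^2
 \le4\pi k_1\|w\|_2^2 .
\]
By Proposition~\ref{prop:BPS}(2), such $w$ form a space of dimension $4k_1>0$.
Hence $p=1$.  The first inequality also shows that the linear map
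$w\mapsto\int E^1\cdot w\in\Hq$ is injective on this space.  Thus $4k_1\le4$.
\end{proof}

\section{Near-BPS uniqueness in charge one}\label{sec:one}

Let $\cH$ be the Hilbert space of variations $v\in L^6\cap H^1_\loc$ with
$\|v\|:=\|v\|_{\tu_0}<\infty$.  Its inner product is written $(\,,)_\cH$.
Cutting off and mollifying shows that $C_c^\infty$ is dense in $\cH$.  Fields
with subscript $0$ belong to $\tu_0$; in particular $\omega_0=-\hat x$.

We call a configuration of finite energy \emph{Higgs-critical} if $\rho\le1$
and $D_iE_i=-U\Phi$.  Solutions with $0<\lambda\le1$ are Higgs-critical by
Lemma~\ref{lem:apriori}.

\subsection{Compactness near the Bogomolny bound}
For a unit field $\omega\in H^2_\loc$ we use 't~Hooft's identity
\begin{equation}\label{eq:tHooft}
\begin{split}
 H_k&:=\omega\cdot B_k
   -\tfrac12\epsilon_{kij}\,\omega\cdot(D_i\omega\times D_j\omega)\\
 &=\bigl(\curl(\omega\cdot A)\bigr)_k
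   -\tfrac12\epsilon_{kij}\,\omega\cdot(\partial_i\omega\times\partial_j\omega).
\end{split}
\end{equation}
In particular, $\dv H=0$.

\begin{prop}[Convergence to the Prasad--Sommerfield monopole]\label{prop:compact}
Let $\lambda_n\downarrow0$, and let $\bu_n$ be Higgs-critical with
$\cE_{\lambda_n}(\bu_n)\to4\pi$ and $N(\bu_n)\to1$.  Then, along a subsequence,
$\bu_n$ is equivalent to $\tu_0+w_n$ with $w_n\to0$ in $\cH$.
\end{prop}
\begin{proof}
By \eqref{eq:Bog}, $\|B_n-E_n\|_2\to0$ and $\|F_n\|_2^2\to8\pi$.  Also
$\|U_n\|_2\to0$ and $\|1-\rho_n\|_6\le C$.

\step{Step 1: second derivatives of the Higgs field.}
Since $A_n\in H^1_\loc$ and $\rho_n\le1$, the Higgs equation gives first
$\Phi_n\in W^{2,3/2}_\loc$ and then $\Phi_n\in H^2_\loc$.  Moreover
$\mathsf DE_n=U_n\Phi_n+B_n\times\Phi_n$.  For a cutoff $\zeta$, the formula
for $\mathsf D^2$ and the Gagliardo--Nirenberg inequality give
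\[
 \|D(\zeta E_n)\|_2^2\le\|\mathsf D(\zeta E_n)\|_2^2
 +C\|B_n\|_2\|\zeta E_n\|_2^{1/2}\|D(\zeta E_n)\|_2^{3/2}.
\]
Absorbing the last term, we obtain $\|DE_n\|_2\le C$ and
\begin{equation}\label{eq:DE}
 \int_{|x|>R+1}|DE_n|^2\le C\int_{|x|>R}\bigl(|F_n|^2+U_n^2\bigr).
\end{equation}
Hence $E_n$ is bounded in $L^6$.  The functions $\rho_n$ are thus uniformly
H\"older continuous, and each tends to $1$ at infinity.

\step{Step 2: a zero of the Higgs field.}
Suppose that $\Phi_n$ has no zero.  Then $\inf\rho_n>0$, and
\[
 \Phi_n\cdot B_n=H+(\rho_n-1)\,\omega_n\cdot B_n+O(|E_n|^2)
\]
on $\R^3$, with $\dv H=0$.  For $\chi_R=\chi(\cdot/R)$, the Bianchi identity
gives
\begin{align*}
 \Bigl|\int\chi_R\langle B_n,E_n\rangle\Bigr|
 &=\Bigl|\int\partial_k\chi_R\;\Phi_n\cdot(B_n)_k\Bigr|\\
 &\le C\|1-\rho_n\|_{L^6(|x|>R)}\|B_n\|_2+C_nR^{-1}\|E_n\|_2^2 .
\end{align*}
Letting $R\to\infty$ gives $N(\bu_n)=0$, which is false for large $n$.  After a
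translation we may therefore assume $\Phi_n(0)=0$.

\step{Step 3: local convergence.}
By Uhlenbeck's weak compactness theorem \cite{Uh,Weh}, an $L^2$ bound on the
curvature provides a subsequence and gauges in which $A_n$ converges weakly in
$H^1_\loc$.  The Higgs equation then bounds $\Phi_n$ in $H^2_\loc$.  The limit
has finite energy $\cE_0\le4\pi$ and satisfies $B=E$, $1-\rho\in L^6$ and
$\Phi(0)=0$.  By Proposition~\ref{prop:BPS}, it is $\tu_0$ after a gauge
transformation.

Since the norms converge, $F_n\to F_0$ strongly in $L^2(\R^3)$.  Hence
$\nabla\rho_n=\omega_n\cdot E_n$ converges to $\nabla h_0$ in $L^2$.  It
follows that $\rho_n-h_0\to0$ in $L^6$, and therefore uniformly.  Together with
\eqref{eq:DE}, we obtain
\begin{equation}\label{eq:tails}
 \lim_{R\to\infty}\limsup_{n\to\infty}
 \int_{|x|>R}\bigl(|F_n|^2+|DE_n|^2+|E_n|^4\bigr)=0 .
\end{equation}

To obtain strong convergence of $A_n$, solve
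$\Delta\Lambda_n=-\dv(A_n-A_0)$ on $\{|x|<2R\}$ with zero boundary values.  Then
$\Lambda_n\to0$ weakly in $H^2$, and strongly in $W^{1,4}\cap L^\infty$.  The
gauge transformation $\exp(-\Lambda_n\times)$ changes $A_n$ by
$\nabla\Lambda_n+o(1)$ in $H^1$.  In the new gauge the divergence of $A_n-A_0$
tends to zero in $L^2$.  So does its curl, because the curvatures converge
strongly.  Thus $A_n\to A_0$ in $H^1(|x|<R)$.  Cutting off $\Lambda_n$ and
letting $R$ grow slowly with $n$, we may assume
\begin{equation}\label{eq:local}
 A_n\to A_0\ \text{ in }H^1_\loc,\qquad \Phi_n\to\Phi_0\ \text{ in }H^2_\loc .
\end{equation}
The second statement follows from the first and the Higgs equation.

\step{Step 4: the exterior gauge.}
Since $h_0(2)>\frac12$, we have $\rho_n\ge\frac12$ on $|x|\ge2$ for large $n$.
Choose a smooth unit field $\omega_n'$ on this region that is uniformly close
to $\omega_n$ and equals $\omega_0$ for $|x|\le R_n$, where $R_n\to\infty$
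slowly.  Rotate $\omega_n$ to $\omega_n'$ by the shortest rotation, cut off on
$2\le|x|\le3$.  Then rotate $\omega_n'$ to $\omega_0$, using the smooth lift to
$SO(3)$ of $\omega'_n$ along rays that starts from the identity on $|x|=R_n$.
These transformations preserve \eqref{eq:local} and give $\omega_n=\omega_0$
for $|x|\ge3$.

In that region put $W_n=D^{A_n}\omega_0$.  Then
\[
 A_n-A_0=\alpha_n\,\omega_0+\omega_0\times(W_n-W_0)
\]
for a real vector field $\alpha_n$, and
\[
 |W_n|\le2|E_n|,\qquad |D^{A_n}W_n|\le C(|DE_n|+|E_n|^2).
\]
By \eqref{eq:tHooft}, $\curl\alpha_n=H_n-H_0$.  This tends to zero in
$L^2(|x|>3)$, by \eqref{eq:tails} and \eqref{eq:local}.

Let $\zeta$ vanish for $|x|\le3$ and equal one for $|x|\ge4$.  Let
$\gamma_n\in L^6$ be the divergence-free field with
$\curl\gamma_n=\curl(\zeta\alpha_n)$.  Then $\|\nabla\gamma_n\|_2\to0$, and
$\zeta\alpha_n-\gamma_n=\nabla\theta_n$ with $\theta_n\to0$ in $H^2_\loc$.
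Rotation about $\omega_0$ through the angle $\zeta\theta_n$ preserves
\eqref{eq:local} and the alignment.  It gives $\alpha_n=\gamma_n$ for
$|x|\ge4$.

\step{Step 5: convergence in $\cH$.}
For $|x|\ge4$, the difference $w_n=\bu_n-\tu_0$ is now
\[
 w_n=\bigl(\gamma_n\omega_0+\omega_0\times(W_n-W_0),\;(\rho_n-h_0)\,\omega_0\bigr).
\]
It belongs to $L^6$, and
\begin{align*}
 |D^{\tu_0}_\mu w_n|\le C\bigl(&|\nabla\gamma_n|+|\nabla(\rho_n-h_0)|
   +|DE_n|+|E_n|^2\\
 &+(1+|\gamma_n|)(|E_n|+|W_0|)+|DW_0|\bigr).
\end{align*}
The field $W_0$ and its derivatives decay exponentially, and
$\|\gamma_n\|_6\to0$.  By \eqref{eq:tails}, the $L^2$ norm of the right side
over $\{|x|>R\}$ is small for large $R$ and $n$.  On $\{|x|<R\}$ we use
\eqref{eq:local}.
\end{proof}

\subsection{Coercivity at the BPS monopole}
In this subsection all operators are taken at $\tu_0$, where
$Q_0(v)=\|\Ima\cD v\|_2^2$.  Let $\cT$ be the closed span in $\cH$ of the
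translation modes $T_y$, $y\in\R^3$, and the gauge modes
\[
 z_\Lambda=(D_\mu\Lambda)_\mu=\cD^*\Lambda,\qquad
 \Lambda\in C_c^\infty(\R^3;\R^3).
\]

\begin{lemma}[Coercivity modulo symmetries]\label{lem:coercive}
There is $c>0$ such that $Q_0(v)\ge c\dist(v,\cT)^2$ for all $v\in\cH$.
\end{lemma}
\begin{proof}
We first identify the kernel of $\cD$ in $\cH$.  If $\cD v=0$, then
$E\cdot v\in L^{3/2}$.  Equation \eqref{eq:Dirac-f} and the
Hardy--Littlewood--Sobolev inequality give $\Phi\cdot v\in L^3$.  Since
$\Phi\times v\in L^2\cap L^6$, we obtain $v\in L^3$.  Then
$E\cdot v\in L^{6/5}$, and the same argument gives $v\in L^2$.

By Proposition~\ref{prop:BPS}(2) the kernel has dimension four, so it equals
$E\,\Hq$.  For imaginary $y$ we have $Ey=T_y$.  The remaining element $E$ is
the limit in $\cH$ of $z_\Lambda$ with $\Lambda=\chi(\cdot/R)\Phi_0$, as
$R\to\infty$.  Hence $\ker\cD\subset\cT$.

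By \eqref{eq:Weitz}, $\|\cD v\|_2^2-\|v\|^2$ is a sum of integrals of the form
$\int F\cdot(v_\mu\times v_\nu)$.  These are weakly continuous on $\cH$, by
Rellich's theorem on balls and Lemma~\ref{lem:product} outside them.  The usual
compactness argument yields
\[
 \|\cD v\|_2^2\ge c\dist(v,\ker\cD)^2\ge c\dist(v,\cT)^2 .
\]

Finally, $\cD z_\Lambda=-D_\mu D_\mu\Lambda$ has no imaginary part.  These
fields are dense in $L^2(\R^3;\R^3)$, since an $L^2$ solution of
$D_\mu D_\mu f=0$ has $|f|$ subharmonic and therefore vanishes.  Choose
$\Lambda_k$ with $\Rea\cD(v-z_{\Lambda_k})\to0$ in $L^2$, and apply the last
inequality to $v-z_{\Lambda_k}$.
\end{proof}

\begin{lemma}[Choice of representative]\label{lem:slice}
If $w\in\cH$ is sufficiently small, then $\tu_0+w$ is equivalent to $\tu_0+v$,
where $\|v\|\le\|w\|$ and
\begin{equation}\label{eq:slice}
 (v,z)_\cH=\int D_\mu v_\nu\cdot(z_\mu\times v_\nu)
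 \qquad\text{for all }z\in\cT .
\end{equation}
\end{lemma}
\begin{proof}
Minimize $\|v\|$ among all $v\in\cH$ for which $\tu_0+v$ is equivalent to
$\tu_0+w$.  Let $y_k$ and $g_k$ be the translations and gauge transformations
along a minimizing sequence.  Comparing the moduli of the Higgs fields gives
\[
 \|h_0(|\cdot+y_k|)-h_0(|\cdot|)\|_6\le C\|w\| .
\]
The left side tends to $2^{1/6}\|1-h_0\|_6$ if $|y_k|\to\infty$.  So $y_k$ is
bounded when $w$ is small.  The transformation law for $A$ then bounds $g_k$ in
$H^2_\loc$.  Passing to weak limits gives a minimizer $v$.

Let $z=z_\Lambda$ or $z=T_y$.  There is a curve $\bu^t$ of configurations
equivalent to $\tu_0$ with $\bu^t=\tu_0+tz+o(t)$ in $\cH$.  For $z_\Lambda$, use
the gauge transformations $\exp(-t\Lambda\times)$.  For $T_y$, translate by $ty$
and apply parallel transport $P_t$ along the segments from $x+ty$ to $x$.  Then
$\partial_t\bu^t=P_tT_y(\cdot+ty)$.  This is continuous in $H^1\subset\cH$,
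because $T_y\in H^1$ and $P_t$ is continuous in $W^{1,\infty}$.

By minimality and covariance of the norm,
$\|\tu_0+v-\bu^t\|_{\bu^t}\ge\|v\|$.  By Lemma~\ref{lem:product}, the covariant
derivatives entering the left side are
\[
 D_\mu v_\nu-tD_\mu z_\nu+t\,z_\mu\times v_\nu+o(t)\qquad\text{in }L^2 .
\]
Differentiation at $t=0$ gives \eqref{eq:slice} for these $z$.  Both sides of
\eqref{eq:slice} are linear and continuous in $z$.
\end{proof}

\begin{prop}[Uniqueness near the Bogomolny bound]\label{prop:unique}
There is $\delta>0$ with the following property.  Let $0<\lambda<\delta$, and
let $\bu$ be Higgs-critical with
\[
 |\cE_\lambda(\bu)-4\pi|+|N(\bu)-1|<\delta .
\]
If $\bu$ is a solution, or if $\cE_\lambda(\bu)\le\cE_\lambda(\tu_\lambda)$,
then $\bu$ is equivalent to $\tu_\lambda$.
\end{prop}
\begin{proof}
Otherwise there are counterexamples $\bu_n$ with $\delta=1/n$.  By
\eqref{eq:limit-energy}, Proposition~\ref{prop:compact} applies both to $\bu_n$
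and to $\tu_{\lambda_n}$.  Using Lemma~\ref{lem:slice}, we replace them by
equivalent configurations
\[
 \bu'=\tu_0+v',\qquad \bu''=\tu_0+v'',
\]
respectively, where $v',v''\to0$ in $\cH$ and both satisfy \eqref{eq:slice}.
The difference $v=(a,\phi)=v'-v''$ is nonzero.

Subtract the two identities \eqref{eq:slice} and use Lemma~\ref{lem:product}.
This gives $|(v,z)_\cH|\le o(1)\|v\|\|z\|$ for all $z\in\cT$.
Lemma~\ref{lem:coercive} then gives $Q_0(v)\ge\frac c2\|v\|^2$.  By
Lemma~\ref{lem:product}, $\cE_0$ is a continuous polynomial on $\tu_0+\cH$.
Hence, for large $n$,
\begin{equation}\label{eq:convex}
 \frac{d^2}{dt^2}\cE_0(\bu''+tv)\ge\frac c4\|v\|^2,\qquad 0\le t\le1 .
\end{equation}

For a solution of bounded energy, Lemma~\ref{lem:apriori} and $0\le U\le\lambda$
give $U\in L^{6/5}$ and $\|U\|_{3/2}\le C\lambda^{1/3}$.  Its field equations
therefore extend by density to $\cH$, and
\begin{equation}\label{eq:critical}
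 d\cE_0[v]=\int U\,\Phi\cdot\phi,\qquad
 \int U|\phi|^2\le C\lambda^{1/3}\|v\|^2 .
\end{equation}
This applies to $\bu''$.  We also have the pointwise identity
\begin{align*}
 &\frac\lambda8\bigl\{(1-|\Phi'|^2)^2-(1-|\Phi''|^2)^2\bigr\}\\
 &\qquad=-U''\,\Phi''\cdot\phi-\frac12U''|\phi|^2
   +\frac\lambda8\bigl(|\Phi'|^2-|\Phi''|^2\bigr)^2 .
\end{align*}
With \eqref{eq:convex} and \eqref{eq:critical}, it gives
\[
 \cE_\lambda(\bu')-\cE_\lambda(\bu'')
 \ge\Bigl(\frac c8-C\lambda^{1/3}\Bigr)\|v\|^2>0 .
\]
So $\bu'$ must be a solution, and \eqref{eq:critical} applies to it as well.
Then \eqref{eq:convex} yields
\begin{align*}
 \frac c4\|v\|^2&\le\int(U'\Phi'-U''\Phi'')\cdot\phi\\
 &=\frac12\int(U'+U'')|\phi|^2
   -\frac\lambda4\int\bigl(|\Phi'|^2-|\Phi''|^2\bigr)^2
 \le C\lambda^{1/3}\|v\|^2 .
\end{align*}
This is impossible for large $n$.
\end{proof}

\begin{remark}\label{rem:limits}
The energy bound in Theorem~\ref{thm:stable} is used in
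Section~\ref{sec:clusters} to reduce to finitely many clusters.  We do not know
whether $\lambda_M$ can be chosen independently of $M$.  Inequality
\eqref{eq:exchange} is not asymptotic, but it carries information only on sets
that are small compared with the Higgs length $1/m$.  For this reason our
argument does not reach couplings of order one.
\end{remark}

\subsection{Completion of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
Let $\delta$ be as in Proposition~\ref{prop:unique}.  By
\eqref{eq:limit-energy}, choose $\lambda_*\le\delta$ so that
$\cE_\lambda(\tu_\lambda)<4\pi+\delta$ for $0<\lambda<\lambda_*$.  Let
$\bu=(A,\Phi)$ satisfy $N(\bu)=1$ and
$\cE_\lambda(\bu)\le\cE_\lambda(\tu_\lambda)$.  We show that $\bu$ is equivalent
to $\tu_\lambda$.

Minimize $\cE_\lambda(A,\Phi+\phi)$ over all $\phi\in L^6\cap H^1_\loc$ with
$D^A\phi\in L^2$.  The Kato--Sobolev inequality and weak lower semicontinuity
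give a minimizer $\Phi^\sharp$.  Smooth compactly supported fields are dense in
this class, so the Bianchi identity gives $N(A,\Phi^\sharp)=1$.  Replacing
$\Phi^\sharp$ by $\Phi^\sharp/\max\{1,|\Phi^\sharp|\}$ stays in the class, and
it lowers the energy unless $|\Phi^\sharp|\le1$.  Thus every minimizer is
Higgs-critical.

By \eqref{eq:Bog},
\[
 4\pi\le\cE_\lambda(A,\Phi^\sharp)\le\cE_\lambda(\bu)\le\cE_\lambda(\tu_\lambda).
\]
Proposition~\ref{prop:unique} shows that $(A,\Phi^\sharp)$ is equivalent to
$\tu_\lambda$.  The last two inequalities are therefore equalities, so $\Phi$ is
itself a minimizer.  The same argument now applies with $\Phi^\sharp=\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The vacuum has zero energy and is stable.  For $\lambda<\lambda_*$, the other
two solutions are stable by Theorem~\ref{thm:min} and the symmetry
$\Phi\mapsto-\Phi$.

Suppose that the converse fails for some $M$.  Then there are
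$\lambda_n\downarrow0$ and stable solutions $\bu_n$, of energy at most $M$, that
are equivalent to none of the three.  Proposition~\ref{prop:clusters} gives
$p\ge1$.  Replacing $\Phi_n$ by $-\Phi_n$ if necessary,
Propositions~\ref{prop:Earnshaw} and \ref{prop:single} give $p=1$ and $k_1=1$.
Hence $\cE_{\lambda_n}(\bu_n)\to4\pi$ and $N(\bu_n)\to1$.  By
Proposition~\ref{prop:unique}, $\bu_n$ is equivalent to $\tu_{\lambda_n}$ for
large $n$.  This contradiction completes the proof.
\end{proof}

\end{document}
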